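\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\sm}{\mathsf m}
\newcommand{\gb}{\beta}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}

\begin{document}

\title[Stretched interacting self-avoiding walk and renewal processes]{The stretched phase of the interacting self-avoiding walk and multidimensional renewal processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
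The self-avoiding walk with nearest-neighbor attraction is the standard lattice model of a polymer in a poor solvent. The polymer is in the stretched phase when it is pulled hard enough to change its free energy. This phase is well understood for purely repulsive or purely attractive interactions and for their small perturbations, but the methods rest on inequalities that fail when the two effects compete. We describe the entire stretched phase in every dimension $d\ge 2$, for every strength of the attraction and every direction of the force. The free energy is real analytic there, so increasing the force produces at most one phase transition. We also prove a local limit theorem, a Brownian scaling limit, and Ornstein--Zernike decay of the two-point function at all subcritical fugacities. We view the polymer as a tilted multidimensional renewal process, as Giacomin and Khatib did for the generalized Poland--Scheraga model, and we show that this process never leaves its Cram\'er regime.
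\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General overview}
A flexible polymer in a poor solvent curls up into a globule, and a force applied to its ends unfolds it \cite{HZ}. The usual lattice model is the interacting self-avoiding walk (ISAW), in which every contact between monomers is rewarded. Its unfolding has been studied numerically \cite{GH,MMRS}, and a partially directed version is exactly solvable \cite{BDL}. At zero temperature, finite chains unfold in several steps \cite{MMRS}. A basic question is whether, at positive temperature, an infinite chain can undergo further transitions once it is stretched, for instance from a thick strand to a thin one.

For non-directed walks, the rigorous understanding of stretched polymers comes from Ornstein--Zernike theory. For the self-avoiding walk it is due to Chayes and Chayes \cite{CC} along the axes and to Ioffe \cite{I} in all directions. Ioffe and Velenik \cite{IV1,IV2} extended it to two classes of interactions and to sufficiently small perturbations of them. In the repulsive class the weight of a concatenation is at most the product of the weights, and in the attractive class it is at least that product. See \cite{KV} for recent work on the repulsive class.

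The ISAW with attraction belongs to neither class: two pieces of the walk may exclude each other, or they may gain an energy proportional to their length. The results of \cite{HH,U} on attractive self-avoiding walks also require weak attraction. To our knowledge, even a law of large numbers for the extension has not been available throughout the stretched phase.

Here we treat the whole stretched phase with no restriction on the attraction. The approach is taken from the analysis of the generalized Poland--Scheraga model by Giacomin and Khatib \cite{GK}. They write the partition function as an exponential factor times the renewal function of a tilted multidimensional renewal process. The free energy is then read off a level set $\{q=1\}$ of the Laplace transform $q$ of the inter-arrival law. It is analytic as long as the relevant point of this level set is interior to the domain where $q$ is finite, which is the \emph{Cram\'er regime}. In their model the point can reach the boundary of the domain, and this creates additional transitions inside the localized phase. We set up the same representation for the ISAW, and prove that the boundary is never reached inside the stretched phase.

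\subsection{The model}
Fix $d\ge2$. Let $\cW_n$ be the set of nearest-neighbor self-avoiding walks $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\bbZ^d$ with $\gamma_0=0$. For a finite subgraph $G$ of $\bbZ^d$, let $\sm(G)$ be the number of unordered pairs of vertices of $G$ that are nearest neighbors in $\bbZ^d$, whether or not they are joined by an edge of $G$. For an attraction $\gb\in\bbR$ and a force $\theta\in\bbR^d$ we set
\begin{equation}
Z_n(\gb,\theta):=\sum_{\gamma\in\cW_n}e^{\gb\sm(\gamma)+\theta\cdot\gamma_n},
\qquad
\bP_n^{\gb,\theta}(\gamma):=\frac{e^{\gb\sm(\gamma)+\theta\cdot\gamma_n}}{Z_n(\gb,\theta)}\,.
\end{equation}
The usual number of contacts is $\sm(\gamma)-n$. Using it in place of $\sm(\gamma)$ gives the same measure and shifts the free energy by $\gb$.

\subsection{The free energy and the stretched phase}
We define
\begin{equation}
F(\gb,\theta):=\limsup_{n\to\infty}\frac1n\log Z_n(\gb,\theta)\,.
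\end{equation}
We do not need to know in advance that this is a limit. In the stretched phase that will follow from Theorem~\ref{th:sharp}.

Since $0\le\sm(\gamma)\le d(n+1)$ and $|\gamma_n|_1\le n$, the function $F$ is finite, convex and Lipschitz. The symmetry $\gamma\mapsto-\gamma$ gives $F(\gb,\theta)\ge F(\gb,0)$, and straight walks give $F(\gb,\theta)\ge\gb+|\theta|_\infty$. So, for each $\gb$, the forces that do not change the free energy form a compact convex set. The \emph{stretched phase} is the open set
\begin{equation}
\cS:=\{(\gb,\theta):\ F(\gb,\theta)>F(\gb,0)\}\,.
\end{equation}

\begin{theorem}\label{th:F}
The function $F$ is real analytic on $\cS$, jointly in $\gb$ and $\theta$, and its Hessian $\Sigma$ with respect to $\theta$ is positive definite on $\cS$. In particular, for every $\gb\in\bbR$ and every unit vector $u$ there is $t_c\in[0,\infty)$ such that $t\mapsto F(\gb,tu)$ is constant on $[0,t_c]$ and is real analytic, with positive first and second derivatives, on $(t_c,\infty)$.
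\end{theorem}

Beyond the critical force, therefore, the force--extension curve has no jump, no plateau and no other singularity. We write $v:=\nabla_\theta F(\gb,\theta)$, which is nonzero on $\cS$.

\subsection{Outline of the approach, sharp estimates and path properties}
Fix $(\gb,\theta)\in\cS$ and call
\begin{equation}\label{eq:level}
s(x):=\theta\cdot x/|\theta|_\infty
\end{equation}
the \emph{level} of $x$. One step changes the level by at most $1$. A vertex $\gamma_k$ with $0<k<n$ is a \emph{cut point} of $\gamma$ if
\begin{equation}\label{eq:cut}
s(\gamma_i)\le s(\gamma_k)-1\ \text{ for all }i<k,
\qquad
s(\gamma_i)\ge s(\gamma_k)+1\ \text{ for all }i>k\,.
\end{equation}
The parts of the walk before and after a cut point do not interact. The times and positions of the cut points therefore form a renewal process in $\bbN\times\bbZ^d$, see \eqref{eq:renewal}. This process is in its Cram\'er regime because of the following mass gap, which is our main estimate.

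\begin{theorem}\label{th:gap}
For every $(\gb,\theta)\in\cS$ there are $C,c>0$ such that, for all $n$,
\begin{equation}
\sum_{\gamma\in\cW_n\ \mathrm{without\ cut\ points}}e^{\gb\sm(\gamma)+\theta\cdot\gamma_n}\le C\,e^{(F(\gb,\theta)-c)n}\,.
\end{equation}
\end{theorem}

The difficulty is that a strand that runs against the force can stick to the rest of the walk, so its cost cannot be estimated separately. We never try to separate strands that interact. The proof has three steps.
\begin{enumerate}
\item A cluster made of many strands, long on average, has no more free energy per monomer than a single walk at zero force (Proposition~\ref{th:bulk}).
\item We slice the walk into slabs orthogonal to the force. By parity, each slab between the endpoints contains a cluster through which an odd number of strands pass. At a suitable scale this cluster can be rewired into one walk, and it accounts for the whole work of the force. By (1), all other clusters are exponentially penalized. Hence a positive fraction of the cross-sections have bounded diameter (Proposition~\ref{th:thin}).
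\item A cut point can be inserted at bounded cost at each such cross-section. There are so many ways of doing this that walks without cut points must be exponentially rare.
\end{enumerate}

Several devices are borrowed. The decomposition at cut points, and the counting in step (3), go back to Kesten's irreducible bridges and pattern theorem \cite{K,MS}. Joining polygons by exchanging two pairs of edges is standard, see \cite{DKY,MS,TJOW}. The tiling by mirror images in Section~\ref{sec:bulkproof} is inspired by chessboard estimates \cite{FILS}, although no reflection positivity is used. The passage from a mass gap to limit theorems follows the pattern of \cite{GK,IV1}.

\begin{theorem}\label{th:sharp}
There is a positive real analytic function $a$ on $\cS$ such that the following hold.
\begin{enumerate}
\item For $(\gb,\theta)\in\cS$ there is $c>0$ such that $Z_n(\gb,\theta)=a\,e^{nF(\gb,\theta)}(1+O(e^{-cn}))$.
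\item Fix $\gb$. Uniformly for $\theta$ in compact subsets of $\{\theta:(\gb,\theta)\in\cS\}$ and for $x\in\bbZ^d$ with $x_1+\dots+x_d\equiv n\pmod 2$,
\begin{equation}\label{eq:llt}
\bP_n^{\gb,\theta}(\gamma_n=x)=\frac{2}{\sqrt{(2\pi n)^d\det\Sigma}}
\Big(e^{-(x-nv)\cdot\Sigma^{-1}(x-nv)/(2n)}+o(1)\Big).
\end{equation}
\item Fix $\gb$ and any $\gl>F(\gb,0)$. The convex body $\{\theta:F(\gb,\theta)\le\gl\}$ has a real analytic boundary with positive Gaussian curvature. Let $D$ be its support function. As $|x|\to\infty$,
\begin{equation}\label{eq:OZ}
\sum_{n\ge0}\ \sum_{\gamma\in\cW_n:\,\gamma_n=x}e^{\gb\sm(\gamma)-\gl n}
\sim\frac{a\;e^{-D(x)}}{\sqrt{(2\pi t)^{d-1}\,(v\cdot\Sigma^{-1}v)\,\det\Sigma}}\,.
\end{equation}
Here $a$, $v$ and $\Sigma$ are evaluated at the boundary point $\theta$ for which $D(x)=\theta\cdot x$, and $t>0$ is defined by $x=tv$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:path}
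Let $(\gb,\theta)\in\cS$. Under $\bP_n^{\gb,\theta}$, as $n\to\infty$:
\begin{enumerate}
\item there is $C$ such that, with probability tending to one, every $C\log n$ consecutive vertices of the walk include a cut point;
\item the process $\big((\gamma_{\lfloor nt\rfloor}-ntv)/\sqrt n\big)_{t\in[0,1]}$ converges in law to a Brownian motion with covariance matrix $\Sigma$.
\end{enumerate}
\end{theorem}

\subsection{Open issues and perspectives}

\subsubsection{The critical force}
Our constants degenerate at the boundary of $\cS$. We do not address the value of $t_c$, the order of the transition at $t_c$, or the shape of the polymer outside $\cS$. For $\gb=0$ the critical force is zero \cite{B,IV1}.

\subsubsection{Oriented interactions}
Rewiring may reverse a strand, so we use in an essential way that the energy does not depend on orientation. If parallel contacts were favored over antiparallel ones, two forward strands could bind while the backward strand between them wanders away, much like a Poland--Scheraga loop. In high dimension we expect this to produce transitions inside the stretched phase, similar to those of \cite{GK}. This is only a heuristic.

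\subsection{Organization of the paper}
Section~\ref{sec:bulk} bounds the free energy of configurations with many strands. Section~\ref{sec:gap} proves Theorem~\ref{th:gap}. Section~\ref{sec:ren} introduces the renewal process and proves Theorems~\ref{th:F}, \ref{th:sharp} and \ref{th:path}.

\section{Configurations with many strands}\label{sec:bulk}

In this section $\gb$ is fixed and $F_0:=F(\gb,0)$. Distances are in the sup norm, and a cube of side $r$ has $r^d$ sites. A set of sites is \emph{connected} if it is connected by nearest-neighbor steps. A \emph{snake} in a cube of $\bbZ^{d-1}$ is a self-avoiding path through all its sites. By induction on the dimension, there is a snake starting from any given corner.

A \emph{polygon} is a cycle of $\bbZ^d$. A \emph{forest} is a finite subgraph of $\bbZ^d$ whose components are paths, one-vertex paths being allowed. Every path has two \emph{ends}, and those of a one-vertex path sit at the same site. For a finite subgraph $G$ we write $|G|$ for the number of vertices and $k(G)$ for the number of components, and we set
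\begin{equation}
w_\gl(G):=e^{\gb\sm(G)-\gl|G|}\,.
\end{equation}
This weight depends only on the vertex set. Adding or deleting a vertex changes $\sm$ by at most $2d$, and so changes $w_\gl$ by a bounded factor.

\begin{proposition}\label{th:bulk}
For every $\gep>0$ there is $z\in(0,1)$ such that
\begin{equation}
\sum_G z^{k(G)}\,w_{F_0+\gep}(G)<\infty\,,
\end{equation}
where the sum is over the forests whose vertex set is connected and contains $0$.
\end{proposition}

We first prove an analogous bound for unions of polygons. In this section, constants $C$ depend only on $d$, $\gb$ and $\gep$, unless a subscript indicates otherwise.

\subsection{Merging polygons around a cube}
Let $Q$ be a cube of side at least $2$. A \emph{port} of $Q$ is a pair $(x,e)$ with $x\in Q$, $e\in\{\pm e_1,\dots,\pm e_d\}$ and $x+e\notin Q$. Set $g_0:=4d(2d-1)$. The \emph{ray} of the port $(x,e)$ is the path $x,x+e,\dots,x+g_0e$. Let $\overline Q$ be the set of sites within distance $g_0$ of $Q$. It is important that $g_0$ does not depend on the size of $Q$.

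\begin{lemma}\label{th:merge}
Let $G$ be a union of disjoint polygons. Assume that $G$ contains the rays of a set $Y$ of ports, that it has no other vertex in $\overline Q\setminus Q$, and that each of its polygons that meets $Q$ contains one of these rays. Then the polygons that meet $Q$ can be merged into a single polygon containing all their vertices. This is done by adding vertices of $\overline Q\setminus Q$ and changing only edges with both endpoints in $\overline Q\setminus Q$.
\end{lemma}

\begin{proof}
Make the ports into a graph $\Gamma$ by joining $(x,e)$ to $(x',e)$ when $x$ and $x'$ are neighbors, and $(x,e)$ to $(x,e')$ when $e\perp e'$. The ports with a given $e$ form a \emph{face}, which is a copy of a cube of $\bbZ^{d-1}$.

Any two faces are contained in a common simple path of $\Gamma$. For orthogonal faces, concatenate two snakes that meet at a common corner of $Q$. For opposite faces, link two snakes by a row of ports of a third face, running along an edge of $Q$. Fix one such path for each of the $d(2d-1)$ pairs of faces.

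For $1\le t\le g_0$, call \emph{shell} $t$ the set of sites at distance $t$ from $Q$. We embed a subdivision of $\Gamma$ in this shell. The port $(x,e)$ is sent to $x+te$. Edges within a face are sent to lattice edges. The edge from $(x,e)$ to $(x,e')$ is sent to the L-shaped path from $x+te$ to $x+te'$ through $x+te+te'$. An inner vertex of such a path lies on no ray, and it determines $x$ and $\{e,e'\}$. So this is indeed an embedding.

Give each of the $d(2d-1)$ paths its own four consecutive shells $t,\dots,t+3$, and treat the paths one after another. Let $y_1,y_2,\dots$ be the ports of $Y$ on the current path, in order. For $i=1,2,\dots$, if the rays of $y_i$ and $y_{i+1}$ currently belong to different polygons, do the following. Use the shells $t,t+1$ if $i$ is odd, and the shells $t+2,t+3$ if $i$ is even. Delete from each of the two rays its edge between these two shells. Then add, in both shells, the image of the segment of the path from $y_i$ to $y_{i+1}$.

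The interior of this segment contains no port of $Y$, and segments whose indices have the same parity are disjoint. So the added paths use only vacant sites, and the operation merges two polygons into one. Afterwards all the rays on the current path belong to one polygon. Any two ports of $Y$ lie on one of our paths, so the lemma follows.
\end{proof}

\subsection{A dilute gas of polygons}

\begin{lemma}\label{th:gas}
For every $\gep>0$ there is $C$ such that, for every $z\in(0,1/C]$ and every cube $B$,
\begin{equation}
\sum_G z^{k(G)}\,w_{F_0+\gep}(G)\le C\,e^{Cz|B|}\,,
\end{equation}
where the sum is over the unions of disjoint polygons contained in $B$.
\end{lemma}

\begin{proof}
Let $\rho$ be a large integer. There are $\rho^d$ grids that partition $\bbZ^d$ into \emph{cells} $x_0+\rho y+[0,\rho)^d$, $y\in\bbZ^d$. A pair of neighbors is separated by a fraction $1/\rho$ of these grids. Given $G$, we can therefore choose a grid that separates at most $d|G|/\rho$ neighboring pairs of vertices of $G$.

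Call a polygon \emph{small} if it lies in one cell, and set the small polygons aside. Translate the cell with index $y$ by $2g_0y$, together with its contents. Replace each edge of $G$ between two cells by a straight segment with $2g_0$ new vertices. The sets $\overline Q$, for the translated cells $Q$, partition $\bbZ^d$, and each $Q$ satisfies the hypotheses of Lemma~\ref{th:merge}. As long as some cell meets two different polygons, apply that lemma to it. No cell is treated twice, and at most $k(G)$ cells are treated. Call the resulting polygons \emph{large}.

The small and large polygons together number at most $k(G)$. We have added at most $2g_0d|G|/\rho+C_\rho k(G)$ vertices. Two neighboring vertices of $G$ in the same cell end up in the same large polygon, unless one of them is among the at most $\rho^dk(G)$ vertices of small polygons. Summing over the small and large polygons $P$, we get
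\[
\Big||G|-\sum_P|P|\Big|+\Big|\sm(G)-\sum_P\sm(P)\Big|\le C|G|/\rho+C_\rho k(G)\,.
\]
Fix $\rho$ so large that this implies, for some $C_1\ge1$,
\begin{equation}\label{eq:compare}
w_{F_0+\gep}(G)\le C_1^{k(G)}\prod_Pw_{F_0+\gep/2}(P)\,.
\end{equation}

The grid, the set of small polygons and the set of large polygons determine $G$, because no edge with an endpoint in a cell has been changed. The large polygons lie in a cube of volume at most $C|B|$ that depends only on $B$ and the grid. Deleting an edge at $0$ turns a polygon through $0$ into a walk with the same vertices. Hence, by the definition of $F_0$,
\[
\sum_{P\ni0}w_{F_0+\gep/2}(P)<\infty\,.
\]
For $C_1z\le1$, inequality \eqref{eq:compare} bounds $z^{k(G)}w_{F_0+\gep}(G)$ by $\prod_Pf(P)$, where $f(P):=C_1z\,w_{F_0+\gep/2}(P)$. The sum of $\prod_Pf(P)$ over all subsets of a family of polygons is at most $\exp(\sum_Pf(P))$. So the sum in the statement is at most $\rho^de^{Cz|B|}$.
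\end{proof}

\subsection{Proof of Proposition~\ref{th:bulk}}\label{sec:bulkproof}
Write $w:=w_{F_0+\gep/2}$ and let $r$ be a large integer. The constants $C$ do not depend on $r$.

\smallskip\noindent
\emph{Step 1: one box.}
Let $B:=\{1,\dots,r\}^d$ and let $Y$ be a set of ports of $B$. Let $\cG(Y)$ be the set of forests in $B$ that have, at each site, exactly as many ends as $Y$ has ports. We claim that
\begin{equation}\label{eq:box}
U(Y):=\sum_{G\in\cG(Y)}w(G)\le C\,(Cr^d)^{|Y|}\,.
\end{equation}

Let $\nu$ be even. Reflecting $(B,Y)$ repeatedly in the hyperplanes $x_i\in(r+1)\bbZ$ produces $\nu^d$ copies of it inside the cube $\{0,\dots,\nu(r+1)\}^d$. In each copy, place the image of an arbitrary element of $\cG(Y)$, chosen separately for each copy. For every port $(x,e)$ in every copy of $Y$, add the vertex $x+e$ and the edge $\{x,x+e\}$. By mirror symmetry every vertex now has degree $2$, except for the added vertices on the faces of the large cube.

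Each of these faces carries a multiple of $\nu^{d-1}$ such vertices, hence an even number, and they lie in its relative interior. Join them in consecutive pairs along a snake of that relative interior. The result is a union of at most $\nu^d|Y|$ polygons, and it determines the forests that were chosen.

Different copies of $B$ are not adjacent, and we have added at most $\nu^d|Y|+C_r\nu^{d-1}$ vertices. By Lemma~\ref{th:gas} with $z=r^{-d}$,
\[
U(Y)^{\nu^d}\,(Cr^d)^{-\nu^d|Y|}\,e^{-C_r\nu^{d-1}}\le Ce^{C\nu^d}.
\]
Taking the $\nu^d$-th root and letting $\nu\to\infty$ gives \eqref{eq:box}.

\smallskip\noindent
\emph{Step 2: many boxes.}
Let $G$ be a forest as in the statement, with $|G|=N$. Choose a grid of boxes of side $r$ that separates at most $b:=\lfloor dN/r\rfloor$ neighboring pairs of vertices of $G$. We record the following data.
\begin{itemize}
\item The grid: $r^d$ choices.
\item The set of boxes that meet $G$. It is connected, contains the box of $0$ and has at most $b+1$ elements: at most $C^{b+1}$ choices.
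\item The edges of $G$ between different boxes. There are at most $b$ of them, among at most $2dr^{d-1}(b+1)$ candidates: at most $(Cr^{d})^{b+1}$ choices.
\item The set of boxes that contain an end of $G$: at most $2^{b+1}$ choices.
\end{itemize}
The weight $w(G)$ is at most $e^{|\gb|b}$ times the product of the weights of the restrictions of $G$ to the boxes. In a box with no end of $G$, the restriction belongs to a translate of $\cG(Y)$, where $Y$ is determined by the data. The sizes of these sets $Y$ add up to at most $2b$.

At most $2k(G)$ boxes contain an end, and the total weight of all forests in one box is at most some $C_r>1$. Choose $z:=C_r^{-2}$, so that $z^{k(G)}$ compensates for these boxes. With \eqref{eq:box} we obtain
\[
\sum_{G:\,|G|=N}z^{k(G)}w(G)\le r^d\,(Cr^{3d})^{dN/r+1}\,.
\]
For $r$ large, the right-hand side is $O(e^{\gep N/4})$. Multiplying by $e^{-\gep N/2}$ and summing over $N$ completes the proof.
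\qed

\section{The mass gap}\label{sec:gap}

Fix $(\gb,\theta)\in\cS$. By the symmetries of the lattice we may assume that $\theta_1=|\theta|_\infty$. Set
\[
\gl:=F(\gb,\theta),\qquad \delta:=\gl-F_0\in(0,\theta_1],\qquad \alpha:=\delta/(2\theta_1)\,.
\]
For $\gamma\in\cW_n$ let
\begin{equation}\label{eq:W}
W(\gamma):=e^{\gb\sm(\gamma)+\theta\cdot\gamma_n-\gl n}=e^{\gl+\theta\cdot\gamma_n}\,w_\gl(\gamma)\,,
\end{equation}
and write $W(\cA)$ for the total weight of a set $\cA$ of walks. By the definition of $\gl$,
\begin{equation}\label{eq:subexp}
W(\cW_n)\le e^{o(n)}\,.
\end{equation}

For $j\in\bbZ$, \emph{layer} $j$ is the set $\{x:j\le s(x)<j+1\}$. Neighboring sites lie in the same layer or in consecutive layers. Since $s(e_1)=1$, every line parallel to $e_1$ meets every layer in exactly one site. We write $\pi(x):=(x_2,\dots,x_d)$.

For $\gamma\in\cW_n$, let $L=L(\gamma)$ be the index of the layer of $\gamma_n$. Then
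\begin{equation}\label{eq:short}
W(\gamma\in\cW_n:L<\alpha n)\le e^{\theta_1(\alpha n+1)-\gl n}Z_n(\gb,0)\le e^{-\delta n/2+o(n)}\,.
\end{equation}
So only the walks with $L\ge\alpha n$ matter.

\subsection{Rewiring an odd number of strands}

\begin{lemma}\label{th:close}
For every $R\in\bbN$ there is $g=g(R)$ with the following property. Let $G$ be a forest contained in the layers below $j$, and let $\Delta\subset\bbZ^{d-1}$ be a cube of side $R+1$ with lowest corner $o$. Let $E$ be a set of ends of $G$, of odd cardinality, all located in layer $j-1$ and in $\pi^{-1}(\Delta)$. Delete the one-vertex paths whose two ends are in $E$. Then, by adding edges and vertices, the new vertices lying in $\pi^{-1}(\Delta)$ and in the layers $j,\dots,j+g-1$, one can obtain a forest $G'$ such that:
\begin{enumerate}
\item the ends of $G'$ are the ends of $G$ that are not in $E$, and one new end;
\item $G'$ has exactly one vertex in each of the layers $j+g-2$ and $j+g-1$, both vertices project to $o$, and the second one is the new end.
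\end{enumerate}
The same holds with the order of the layers reversed.
\end{lemma}

\begin{proof}
On $\pi^{-1}(\Delta)$ the function $s(x)-x_1$ varies by at most $(d-1)R$. With $g:=|\Delta|+dR+3$, there is therefore an integer $t$ such that all sites of $\pi^{-1}(\Delta)$ with $t\le x_1\le t+|\Delta|$ lie in the layers $j,\dots,j+g-3$.

After the deletions, the remaining ends in $E$ are still odd in number. They sit at distinct sites of one layer, hence on distinct lines parallel to $e_1$. Prolong them in the direction $e_1$ up to the hyperplane $x_1=t$, and order them along a snake of $\Delta$ that starts at $o$.

A path has only two ends. So if at least three of our ends remain, two consecutive ones belong to different paths. Join these two along the snake in the current hyperplane, and prolong all the others by one step $e_1$. This creates no cycle and no intersection. Repeat until one end remains, which takes fewer than $|\Delta|$ rounds. Lead this end to $o$ along the snake, and prolong it in the direction $e_1$ up to layer $j+g-1$. The reversed statement is proved in the same way.
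\end{proof}

Let $\kappa,R$ and $M\ge2$ be integers. A forest is a \emph{$(\kappa,R,M)$-link} if it has at most $\kappa M$ vertices and, for some $j$:
\begin{itemize}
\item it lies in the layers $j,\dots,j+M-1$, and all its ends are in the first or the last of these layers;
\item in each of these two layers, the ends are odd in number and within distance $R$ of each other.
\end{itemize}

\begin{lemma}\label{th:link}
Fix $\kappa$ and $R$. As $M\to\infty$, the sum of $e^{\theta_1M}w_\gl(G)$ over the $(\kappa,R,M)$-links with one marked vertex, counted up to translation, is at most $e^{o(M)}$.
\end{lemma}

\begin{proof}
Choose a link $G$ in each translation class. Apply Lemma~\ref{th:close} to the ends in its last layer, and the reversed statement to the ends in its first layer. The result is a forest with exactly two ends, hence a single path. Orient it upwards and translate it to start at $0$. This gives a walk $\gamma$ with at most $\kappa M+C_R$ steps, whose endpoint has level at least $M$.

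Up to translation, $G$ and $\gamma$ differ only within distance $C_R$ of the two endpoints of $\gamma$. Hence $e^{\theta_1M}w_\gl(G)\le C_RW(\gamma)$, and each $\gamma$ arises from at most $C_R$ classes. There are at most $\kappa M$ choices for the marked vertex. The sum is thus at most $C_R\,\kappa M\sum_{n\le\kappa M+C_R}W(\cW_n)$, and we conclude by \eqref{eq:subexp}.
\end{proof}

\subsection{Many cross-sections are thin}
We call the interface between layers $j-1$ and $j$ \emph{section} $j$. Let $A_j$ be the set of vertices of $\gamma$ in these two layers. Section $j$ is \emph{$R$-thin} if $A_j$ has diameter at most $R$. Note that each of the sections $1,\dots,L$ is crossed by an odd number of edges of $\gamma$.

\begin{proposition}\label{th:thin}
There are $R,C,c>0$ with the following property. The walks in $\cW_n$ for which $L\ge\alpha n$, and for which fewer than $L/4$ of the sections $1,\dots,L$ are $R$-thin, have total weight $W$ at most $Ce^{-cn}$.
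\end{proposition}

\begin{proof}
Set
\[
\eta:=\alpha/104,\qquad \kappa:=\lceil 4/(\alpha\eta)\rceil,\qquad I:=\lceil\kappa^2/\eta\rceil\,.
\]
Then $13\eta\theta_1=\delta/16$ and $13\eta\le1/16$. We use scales $R_1:=1$ and $R_{i+1}:=\kappa M_i$ for $1\le i\le I$. The integer $M_i\ge\max(R_i,16)$ will be chosen at the end of the proof, in terms of $R_i$. Set $R:=R_{I+1}$. Let $n$ be large and let $\gamma$ be a walk as in the statement.

\smallskip\noindent
\emph{Step 1: choice of a scale.}
Say that section $j$ is \emph{$i$-good} if $|A_j|\le\kappa$ and no two points of $A_j$ are at a distance in $(R_i,R_{i+1}]$. Since $\sum_j|A_j|=2(n+1)\le\kappa\eta L$, at most $\eta L$ sections have $|A_j|>\kappa$. Any other section fails to be $i$-good for at most $\kappa^2$ values of $i$. So there is $i\le I$ such that at most $2\eta L$ of the sections $1,\dots,L$ are not $i$-good. It suffices to bound the weight of the walks that have a given such $i$. We write $M:=M_i$, and say good instead of $i$-good.

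\smallskip\noindent
\emph{Step 2: slabs and blocks.}
There are at most $2dn$ neighboring pairs of vertices of $\gamma$, and each straddles at most one section. By Markov's inequality, we can select the sections in one residue class modulo $M$ in such a way that:
\begin{itemize}
\item at most $b:=6dn/M$ neighboring pairs straddle a selected section;
\item at most $6\eta L/M$ of the selected sections among $1,\dots,L$ are not good.
\end{itemize}
A \emph{slab} consists of the $M$ layers between two consecutive selected sections. Split the set of vertices of $\gamma$ in each slab into connected components. Each component, with the edges of $\gamma$ that it contains, is called a \emph{block}. Blocks are forests with connected vertex sets. Altogether they consist of at most $b+1$ paths, and
\begin{equation}\label{eq:factor}
w_\gl(\gamma)\le e^{|\gb|b}\prod_{\text{blocks }G}w_\gl(G)\,.
\end{equation}

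A slab is \emph{regular} if it is bounded by two good sections among $1,\dots,L$ and contains at most $\kappa M$ vertices of $\gamma$. At most $(n+1)/(\kappa M)\le\eta L/M$ slabs contain more vertices than that. The number $J$ of regular slabs therefore satisfies
\begin{equation}\label{eq:J}
MJ\ge(1-13\eta)L-2M\,.
\end{equation}

\smallskip\noindent
\emph{Step 3: main blocks.}
A regular slab contains neither $\gamma_0$ nor $\gamma_n$. So the ends of its blocks correspond to the edges of $\gamma$ that cross its two bounding sections. An odd number of edges cross the lower section. Hence some block has an odd number of ends in the first layer of the slab, and consequently also in the last. Choose one such block and call it the \emph{main} block of the slab.

The main block is connected and has at most $\kappa M$ vertices, so its diameter is less than $\kappa M=R_{i+1}$. Since the bounding sections are good, its ends on either side are within distance $R_i$ of each other. Thus it is a $(\kappa,R_i,M)$-link.

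Let $V$ be the number of vertices of $\gamma$ outside the main blocks. Each regular slab has $M-1$ sections in its interior. If such a section $j$ is not $R$-thin, then $A_j$ is not contained in the main block, because $R\ge R_{i+1}$. Each vertex belongs to two of the sets $A_j$. By \eqref{eq:J}, for large $n$,
\begin{equation}\label{eq:V}
V\ge\tfrac12\big((M-1)J-L/4\big)\ge L/4\,.
\end{equation}

Let $z$ be given by Proposition~\ref{th:bulk} with $\gep=\delta/2$. Define
\[
f(G):=\begin{cases}
e^{\theta_1M}w_\gl(G)&\text{for a main block,}\\
z^{k(G)}w_{F_0+\delta/2}(G)&\text{for any other block.}
\end{cases}
\]
Use \eqref{eq:W}, the bound $\theta\cdot\gamma_n\le\theta_1(L+1)$, and \eqref{eq:factor}--\eqref{eq:V}. We get
\begin{equation}\label{eq:gain}
\begin{split}
W(\gamma)&\le C\,e^{\theta_1(L-MJ)-\delta V/2}\,(e^{|\gb|}/z)^{b}\prod_Gf(G)\\
&\le C_M\,e^{-\delta\alpha n/16}\,(e^{|\gb|}/z)^{b}\prod_Gf(G)\,.
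\end{split}
\end{equation}

\smallskip\noindent
\emph{Step 4: summation.}
We encode $\gamma$ as follows. Start a list with the block that contains $0$, rooted at $0$. Scan the blocks in the order of the list, the vertices of each block in lexicographic order, and the $2d$ directions at each vertex in a fixed order. Whenever the neighbor in the current direction belongs to a block that is not yet listed, append that block, rooted at that neighbor, and mark the current position of the scan. Use a second kind of mark for the positions at which an edge of $\gamma$ crosses a selected section upwards.

The walk is determined by the list of rooted blocks, each taken up to translation, and by the two sets of marks. Each set of marks has at most $b=6dn/M$ elements among at most $4dn$ positions. So there are at most $e^{o(1)n}$ choices for the marks, where $o(1)\to0$ as $M\to\infty$.

The list has at most $b+1$ entries, and we label each entry as main or not. By Lemma~\ref{th:link} and Proposition~\ref{th:bulk}, the sum of $f$ over all possible labeled entries is at most $e^{o(M)}$, for fixed $\kappa$ and $R_i$. Summing \eqref{eq:gain} over all codes therefore gives at most
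\[
C_M\,n\,e^{-\delta\alpha n/16+\epsilon_i(M)n}\,,
\]
where $\epsilon_i(M)\to0$ as $M\to\infty$ with $R_i$ fixed. It remains to choose $M_i$ so that $\epsilon_i(M_i)\le\delta\alpha/32$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:gap}}
Fix $R$ as in Proposition~\ref{th:thin} and let $g:=g(R)$. Constants may now depend on $R$. Let $\cA_n$ be the set of walks in $\cW_n$ that have no cut point, satisfy $L\ge\alpha n$, and have at least $L/4$ thin sections among $1,\dots,L$. By \eqref{eq:short} and Proposition~\ref{th:thin}, it suffices to show that $W(\cA_n)$ decays exponentially.

We use the following restatement of \eqref{eq:cut}, valid because a step changes the level by at most $1$. A vertex $x$ of $\gamma$ is a cut point if and only if
\begin{equation}\label{eq:cut2}
s(\gamma_0)<s(x)<s(\gamma_n)\quad\text{and}\quad|s(y)-s(x)|\ge1\text{ for every other vertex }y\,.
\end{equation}
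In particular, each layer contains at most one cut point.

\smallskip\noindent
\emph{One insertion.}
Let $j\in\{1,\dots,L\}$ be a thin section of a walk $\gamma$, and let $\Delta$ be a cube of side $R+1$ that contains $\pi(A_j)$. Removing the edges that cross section $j$ splits $\gamma$ into a lower and an upper forest. Each has one end coming from an endpoint of $\gamma$, and an odd number of ends coming from the removed edges.

Translate the upper forest by $2ge_1$. Apply Lemma~\ref{th:close} to the ends of the second kind, upwards for the lower forest and downwards for the upper one, with the same $\Delta$. Each forest becomes a single path. The two new ends lie in the layers $j+g-1$ and $j+g$, on the same line parallel to $e_1$, and we join them. We obtain a self-avoiding walk from $0$ to $\gamma_n+2ge_1$. By \eqref{eq:cut2}, its vertex in layer $j+g-1$ is a cut point, which we call \emph{distinguished}.

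Only a bounded number of vertices have been added or deleted. The neighboring pairs that were pulled apart lie in $A_j$, so their number is bounded as well. Hence the length changes by at most $C$, and $W$ changes by a factor between $1/C$ and $C$.

\smallskip\noindent
\emph{Many insertions.}
A walk $\gamma\in\cA_n$ has a family of at least $\alpha n/8$ thin sections among $1,\dots,L$ whose indices have the same parity. Let $t:=\lfloor\zeta n\rfloor$, where $\zeta\le\alpha/8$ is chosen below. Select any $t$ sections from this family and perform an insertion at each, from the top down. An insertion at section $j$ does not affect the layers below $j-1$, so the remaining selected sections stay thin. The resulting walk $\gamma'$ has at most $n+Ct$ steps, and $W(\gamma')\ge C^{-t}W(\gamma)$.

We bound the number of pairs (walk, selection) that produce a given $\gamma'$. Consider a vertex of $\gamma'$ that is more than two layers away from all inserted layers. It satisfies \eqref{eq:cut2} for $\gamma'$ only if the corresponding vertex of $\gamma$ satisfies it for $\gamma$, and $\gamma$ has no cut point. Thus $\gamma'$ has at most $(2g+4)t$ cut points, and there are at most $2^{(2g+4)t}$ possibilities for the set of distinguished ones. This set determines the inserted layers, and hence the selection. It also determines $\gamma$ outside $t$ known regions of bounded size. So there are at most $C^t$ such pairs.

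By \eqref{eq:subexp}, there is therefore $C_2\ge1$, independent of $\zeta$, such that
\[
\binom{\lceil\alpha n/8\rceil}{t}\,W(\cA_n)\le C_2^{\,t}\sum_{n'\le n+Ct}W(\cW_{n'})\le C_2^{\,t}\,e^{o(n)}\,.
\]
The binomial coefficient is at least $(\alpha/(8\zeta))^t$. Taking $\zeta:=\alpha/(16C_2)$ gives $W(\cA_n)\le2^{-t}e^{o(n)}$, which completes the proof.
\qed

\section{The renewal process}\label{sec:ren}

We keep the notation of Section~\ref{sec:gap}. The level function, and hence the notion of cut point, always refers to the fixed force $\theta$, even when the parameters are varied.

\subsection{Renewal representation and proof of Theorem~\ref{th:F}}
Write $T(\gamma)$ for the number of steps of a walk and $X(\gamma)$ for its endpoint. Let $\cN$ be the set of walks from $0$ with $T\ge1$ and no cut point, and define
\[
\begin{split}
\cN^-&:=\{\gamma\in\cN:\ s(\gamma_i)\le s(X(\gamma))-1\text{ for all }i<T(\gamma)\}\,,\\
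\cN^+&:=\{\gamma\in\cN:\ s(\gamma_i)\ge1\text{ for all }i>0\}\,,
\qquad\cP:=\cN^-\cap\cN^+\,.
\end{split}
\]
A walk that has a cut point splits at its cut points into one element of $\cN^-$, some number $k\ge0$ of elements of $\cP$, and one element of $\cN^+$. Conversely, any such sequence concatenates into a self-avoiding walk whose cut points are exactly the junctions. A vertex before a cut point and a vertex after it differ in level by at least $2$, so they are not neighbors. Hence $\sm$, like $T$ and $X$, is additive over the pieces.

For $\cA\subset\cN$ set
\begin{equation}
q_\cA(\gb',\theta',\gl'):=\sum_{\gamma\in\cA}e^{\gb'\sm(\gamma)+\theta'\cdot X(\gamma)-\gl'T(\gamma)}\,,
\qquad q:=q_\cP\,.
\end{equation}
Since $\sm\le d(T+1)$ and $|X|_1\le T$, Theorem~\ref{th:gap} shows that these series converge absolutely, and are holomorphic, in a complex neighborhood of $(\gb,\theta,\gl)$. For real parameters in this neighborhood, the decomposition gives
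\begin{equation}\label{eq:gf}
\sum_{n\ge1}e^{-\gl'n}Z_n(\gb',\theta')=q_\cN+q_{\cN^-}\,q_{\cN^+}\sum_{k\ge0}q^k\,.
\end{equation}
The left-hand side is finite for $\gl'>F(\gb',\theta')$ and infinite for $\gl'<F(\gb',\theta')$. As $F$ and $q$ are continuous, it follows that
\begin{equation}\label{eq:q=1}
q\big(\gb',\theta',F(\gb',\theta')\big)=1
\end{equation}
for all real $(\gb',\theta')$ near $(\gb,\theta)$. Since $\partial_{\gl'}q<0$, the analytic implicit function theorem shows that $F$ is real analytic near $(\gb,\theta)$.

By \eqref{eq:q=1}, $W$ is a probability measure on $\cP$. We denote it by $\bP$, with expectation $\bE$. Under $\bP$ the pair $(T,X)$ has exponential tails. Let $\tau\subset(\bbN\cup\{0\})\times\bbZ^d$ be the renewal process started at $(0,0)$ whose inter-arrivals have the law of $(T,X)$. The decomposition then reads
\begin{equation}\label{eq:renewal}
\begin{split}
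&W(\gamma\in\cW_n:\gamma_n=x)=W(\gamma\in\cN\cap\cW_n:\gamma_n=x)\\
&\qquad+\sum_{\gamma^\pm\in\cN^\pm}W(\gamma^-)W(\gamma^+)\,
\bP\Big((n,x)-(T,X)(\gamma^-)-(T,X)(\gamma^+)\in\tau\Big).
\end{split}
\end{equation}
This is the counterpart of the representation in \cite{GK}. Differentiating \eqref{eq:q=1} gives
\begin{equation}\label{eq:vSigma}
v=\frac{\bE[X]}{\bE[T]}\,,\qquad
\Sigma=\frac{\bE\big[(X-Tv)\otimes(X-Tv)\big]}{\bE[T]}\,.
\end{equation}

The single step $e_1$ belongs to $\cP$. For every unit step $e\perp e_1$, the walk with steps $e_1,e_1,e,e_1,e_1$ is a concatenation of elements of $\cP$. So the group generated by the support of $(T,X)$ contains $(1,e_1)$ and $(1,\pm e_i)$ for $i\ge2$. As $d\ge2$, this group is
\begin{equation}\label{eq:lattice}
\{(n,x)\in\bbZ\times\bbZ^d:\ n+x_1+\dots+x_d\text{ is even}\}\,.
\end{equation}
In particular $(T,X)$ satisfies no linear relation, and $\Sigma$ is positive definite by \eqref{eq:vSigma}. The last assertion of Theorem~\ref{th:F} follows because $t\mapsto F(\gb,tu)$ is convex, minimal at $0$, and unbounded.
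\qed

\subsection{Sharp estimates: proof of Theorem~\ref{th:sharp}}
We drop $\gb$ from the notation, and also write $F$ for its holomorphic extension near $\theta$. Let $\theta'$ be real and close to $\theta$, and let $p\in(\bbR/2\pi\bbZ)^d$. Evaluate the functions $q_\cA$ at the force $\theta'+ip$, with $e^{-\gl'}=ue^{-F(\theta')}$. By Theorem~\ref{th:gap} they are power series in $u$ that converge in a disc of radius larger than $1$, uniformly in $\theta'$ and $p$. For $|u|<1$,
\[
\sum_{n\ge1}u^ne^{-nF(\theta')}Z_n(\theta'+ip)=q_\cN+\frac{q_{\cN^-}\,q_{\cN^+}}{1-q}\,.
\]

At $\theta'=\theta$ we have $q=\bE[u^Te^{ip\cdot X}]$. By \eqref{eq:lattice}, this equals $1$ with $|u|\le1$ only at $(u,p)=(1,0)$ and at $(u,p)=(-1,p_*)$, where $p_*:=(\pi,\dots,\pi)$. The two points are related by the identity $Z_n(\theta'+ip+ip_*)=(-1)^nZ_n(\theta'+ip)$. Near the first point, $1-q$ has a single zero in $u$, which is simple and lies at $u=e^{F(\theta')-F(\theta'+ip)}$.

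By compactness and Cauchy's formula, for every small $p_0>0$ there is $c>0$ such that, uniformly for $\theta'$ near $\theta$,
\begin{equation}\label{eq:pole}
Z_n(\theta'+ip)=a(\theta'+ip)\,e^{nF(\theta'+ip)}+O\big(e^{n(F(\theta')-c)}\big)\quad\text{for }|p|\le p_0\,,
\end{equation}
while $Z_n(\theta'+ip)=O(e^{n(F(\theta')-c)})$ when $p$ is at distance more than $p_0$ from both $0$ and $p_*$. Here $a:=q_{\cN^-}q_{\cN^+}/(-\partial_{\gl'}q)$, evaluated at $\gl'=F$. It is analytic, also in $\gb$, and positive for real parameters. Taking $p=0$ proves (1).

For small $p$ we have
\[
F(\theta'+ip)=F(\theta')+ip\cdot v(\theta')-\tfrac12\,p\cdot\Sigma(\theta')p+O(|p|^3)\,.
\]
Insert this and \eqref{eq:pole} into the inversion formula
\[
\bP_n^{\gb,\theta'}(\gamma_n=x)=\frac1{(2\pi)^d}\int e^{-ip\cdot x}\,\frac{Z_n(\theta'+ip)}{Z_n(\theta')}\,\mathrm dp\,.
\]
When $x$ has the parity of $n$, the neighborhoods of $0$ and $p_*$ give equal contributions, and the rest is exponentially small. Rescaling $p$ by $\sqrt n$ and using dominated convergence gives \eqref{eq:llt}, uniformly in $x$ and in $\theta'$ near $\theta$. A finite covering proves (2).

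For (3), the boundary $\{F=\gl\}$ is a compact subset of the stretched phase. On it, $\nabla F\ne0$ and the Hessian of $F$ is positive definite. This proves the geometric statement. Given $x\neq0$, let $\theta$ and $t$ be as in the theorem. By (1), the left-hand side of \eqref{eq:OZ} equals
\begin{equation}\label{eq:sumn}
e^{-D(x)}\sum_na\,\big(1+O(e^{-cn})\big)\,\bP_n^{\gb,\theta}(\gamma_n=x)\,,
\end{equation}
with constants that are uniform on the boundary. For small $h\in\bbR^d$, statements (1) and (2) give
\[
\bP_n^{\gb,\theta}(\gamma_n=x)=e^{-h\cdot x}\,\frac{Z_n(\theta+h)}{Z_n(\theta)}\,\bP_n^{\gb,\theta+h}(\gamma_n=x)
\le Cn^{-d/2}e^{-h\cdot(x-nv)+Cn|h|^2}.
\]
Since $x=tv$, optimizing over small $h$ yields the bound
\[
Cn^{-d/2}\exp\big(-c\min\{(n-t)^2/n,\,|n-t|\}\big).
\]
So the terms of \eqref{eq:sumn} with $|n-t|>A\sqrt t$ are negligible when $t\to\infty$ and then $A\to\infty$. For the other terms we use \eqref{eq:llt}. Only every second $n$ contributes, and the sum is asymptotic to
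\[
\frac{a}{\sqrt{(2\pi t)^d\det\Sigma}}\int_\bbR e^{-y^2(v\cdot\Sigma^{-1}v)/(2t)}\,\mathrm dy\,.
\]
This is \eqref{eq:OZ}.
\qed

\subsection{Path properties: proof of Theorem~\ref{th:path}}
Let $u_m$ be the probability that $m$ is the first coordinate of a point of $\tau$. Since $\bP(T=1)>0$, the renewal theorem gives $u_m\to1/\bE[T]$ and $\inf_mu_m>0$.

We have $W(\cW_n)\to a>0$. So, by Theorem~\ref{th:gap} and \eqref{eq:renewal}, the walk has a cut point with probability tending to one, and the lengths of its first and last pieces have exponential tails, uniformly in $n$. Condition on these two pieces, and let $m$ be the number of remaining steps. The middle part then consists of independent pieces with law $\bP$, conditioned on a renewal at time $m$. This conditioning has density at most $1/u_m\le C$. A union bound over the at most $n$ pieces proves (1).

Consider next the unconditioned infinite concatenation of independent pieces. The vectors $X-Tv$ are centered, with covariance $\bE[T]\,\Sigma$. By Donsker's theorem and the law of large numbers for the lengths of the pieces, this infinite walk satisfies the invariance principle in (2).

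Fix $\gep\in(0,1)$, and let $\sigma$ be the first renewal time after $(1-\gep)m$. On the pieces up to time $\sigma$, the conditioned law has density $u_{m-\sigma}/u_m$, with $u_j:=0$ for $j<0$. This density is bounded and tends to $1$ in probability. So the invariance principle holds under the conditioned law on the time interval $[0,1-\gep]$. The full conditioned law also has bounded density. Hence the oscillation of the rescaled process on $[1-\gep,1]$ tends to zero in probability when $m\to\infty$ and then $\gep\to0$. This proves (2).
\qed

\begin{thebibliography}{99}

\bibitem{B} N.~R.~Beaton, \emph{The critical pulling force for self-avoiding walks}, J. Phys. A {\bf 48} (2015), 16FT03.

\bibitem{BDL} R.~Brak, P.~Dyke, J.~Lee, A.~L.~Owczarek, T.~Prellberg, A.~Rechnitzer and S.~G.~Whittington, \emph{A self-interacting partially directed walk subject to a force}, J. Phys. A {\bf 42} (2009), 085001.

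\bibitem{CC} J.~T.~Chayes and L.~Chayes, \emph{Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures}, Comm. Math. Phys. {\bf 105} (1986), 221--238.

\bibitem{DKY} H.~Duminil-Copin, G.~Kozma and A.~Yadin, \emph{Supercritical self-avoiding walks are space-filling}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 50} (2014), 315--326.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. {\bf 62} (1978), 1--34.

\bibitem{GK} G.~Giacomin and M.~Khatib, \emph{Generalized Poland--Scheraga denaturation model and two-dimensional renewal processes}, Stochastic Process. Appl. {\bf 127} (2017), 526--573; arXiv:1510.07996.

\bibitem{GH} P.~Grassberger and H.-P.~Hsu, \emph{Stretched polymers in a poor solvent}, Phys. Rev. E {\bf 65} (2002), 031807.

\bibitem{HZ} A.~Halperin and E.~B.~Zhulina, \emph{On the deformation behaviour of collapsed polymers}, Europhys. Lett. {\bf 15} (1991), 417--421.

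\bibitem{HH} A.~Hammond and T.~Helmuth, \emph{Self-attracting self-avoiding walk}, Probab. Theory Related Fields {\bf 175} (2019), 677--719.

\bibitem{I} D.~Ioffe, \emph{Ornstein--Zernike behaviour and analyticity of shapes for self-avoiding walks on $\bbZ^d$}, Markov Process. Related Fields {\bf 4} (1998), 323--350.

\bibitem{IV1} D.~Ioffe and Y.~Velenik, \emph{Ballistic phase of self-interacting random walks}, in: Analysis and stochastics of growth processes and interface models, Oxford University Press, 2008, 55--79.

\bibitem{IV2} D.~Ioffe and Y.~Velenik, \emph{The statistical mechanics of stretched polymers}, Braz. J. Probab. Stat. {\bf 24} (2010), 279--299.

\bibitem{K} H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. {\bf 4} (1963), 960--969.

\bibitem{KV} K.~Khettabi and Y.~Velenik, \emph{Typical geometry of self-repelling polymers in a constant force field}, arXiv:2606.24352.

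\bibitem{MS} N.~Madras and G.~Slade, \emph{The self-avoiding walk}, Birkh\"auser, 1993.

\bibitem{MMRS} D.~Marenduzzo, A.~Maritan, A.~Rosa and F.~Seno, \emph{Stretching of a polymer below the $\Theta$ point}, Phys. Rev. Lett. {\bf 90} (2003), 088301.

\bibitem{TJOW} M.~C.~Tesi, E.~J.~Janse van Rensburg, E.~Orlandini and S.~G.~Whittington, \emph{Monte Carlo study of the interacting self-avoiding walk model in three dimensions}, J. Stat. Phys. {\bf 82} (1996), 155--181.

\bibitem{U} D.~Ueltschi, \emph{A self-avoiding walk with attractive interactions}, Probab. Theory Related Fields {\bf 124} (2002), 189--203.

\end{thebibliography}

\end{document}
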